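\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cL}{\mathcal L}
\newcommand{\Tr}{\operatorname{Tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\sft}{\mathsf t}
\newcommand{\sfd}{\mathsf d}
\newcommand{\sfp}{\mathsf p}
\newcommand{\sfq}{\mathsf q}
\newcommand{\sfD}{\mathsf D}
\newcommand{\vs}{\varsigma}

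\title{Fluctuations of the spectrum of arbitrarily deformed\\ GUE and Wigner matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study $A_N+W_N$, where $W_N$ is a complex Hermitian Wigner matrix and $A_N$ is a deterministic Hermitian matrix on which nothing is assumed. When $W_N$ is a GUE, we find all the limits of the eigenvalue process at the scale of the local spacing, at every energy. Each limit is either the sine process or a member of an explicit family indexed by meromorphic functions. We deduce necessary and sufficient conditions on $A_N$ for Tracy--Widom, Pearcey and sine statistics. The results extend to all Wigner matrices with bounded moments as soon as the local spacing is negligible compared with the size of one entry. No rate is required in this condition, and it cannot be removed.
\end{abstract}

\section{Introduction and results}

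\subsection{Motivations}

The local eigenvalue statistics of a large Hermitian Wigner matrix $W_N$ are governed by the sine kernel in the bulk and by the Airy kernel at the edges, whatever the law of the entries \cite{EY,TV}. Adding a deterministic matrix $A_N$ can create other statistics. This article is concerned with two questions: which statistics can appear, and for which $A_N$ does each classical one appear?

When $A_N$ has finite rank, its eigenvalues may create outliers, and the Airy kernel is deformed at the threshold \cite{BBP,Pe}. The fluctuations of outliers depend in general on the law of the entries \cite{CDF}. Deformations of the Airy kernel with infinitely many summable parameters are constructed in \cite{BP,Di}.

For full rank deformations of the GUE, Capitaine and P\'ech\'e \cite{CP}, extending \cite{Sh}, obtained Tracy--Widom fluctuations at edges, finite GUE fluctuations at outliers and Pearcey statistics at merging points. They centre the eigenvalues with a free convolution depending on $N$, as we shall do. They assume that the spectral measure of the normalized deformation has a limit $\nu$ with $\int(t-x)^{-2}d\nu(x)>1$ on its support, and that only finitely many fixed spikes lie away from this support.

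This has since been extended in two directions. For non-Gaussian entries, edge and cusp universality are proved in \cite{LS1,KY,AEKS,EKS,EHR}, provided the normalized deformation and the deterministic approximation of the resolvent stay bounded. Other behaviours occur when this fails \cite{LS2}. Local laws for essentially arbitrary deformations, with errors up to factors $N^\epsilon$, were obtained by Cipolloni, Erd\H os and Henheik \cite{CEH}.

For the GUE, more singular deformations are treated in \cite{LY,CNV1,CNV2,Ra}. Neuschel and Venker \cite{NV} describe the boundary statistics without assuming any convergence of $A_N$, under a bound on a fifth inverse moment. This bound excludes nearby outliers, and only the Airy and Pearcey kernels and a transition between them remain. Assiotis and Li \cite{AL}, extending \cite{KT}, describe the limits of Dyson's Brownian motion taken without rescaling in terms of Laguerre--P\'olya functions, and prove relaxation to the sine process for symmetric power-law data.

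Here we remove all assumptions on $A_N$, and we treat non-Gaussian entries at the same time. The norm of $A_N$, its rank and the way its eigenvalues accumulate near the energy considered are arbitrary. The sufficient conditions of the works above are replaced by necessary and sufficient ones.

\subsection{Model and results}

Let $\lambda_1\ge\dots\ge\lambda_N$ be the eigenvalues of $M_N=A_N+W_N$, where
\begin{itemize}
\item[$(H_1)$] $W_N$ is an $N\times N$ Hermitian matrix. The variables $(W_N)_{ii}$, $\sqrt2\Re(W_N)_{ij}$, $\sqrt2\Im(W_N)_{ij}$, $i<j$, are independent, centred and of variance $1$, and for each $k$ their $k$th moments are uniformly bounded.
\item[$(H_2)$] $A_N$ is any deterministic Hermitian matrix, with eigenvalues $y_1\ge\dots\ge y_N$.
\end{itemize}
We do not divide by $\sqrt N$; the model of \cite{CP} is $M_N/\sqrt N$. The index $N$ is often omitted. Point processes converge in law for the vague topology. Set
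\[
H(\omega)=\omega+\sum_{j=1}^N\frac1{\omega-y_j}.
\]
Let $\rho$ be $N$ times the density of the free convolution of $\frac1N\sum\delta_{y_j}$ with the semicircle law of variance $N$. By \cite{Bi}, the points of the support of $\rho$ at which $\rho$ vanishes are the points $d=H(\zeta)$, where $\zeta\in\R$ satisfies
\begin{equation}\label{zeta}
\sum_jb_j^2=1,\qquad b_j=\frac1{\zeta-y_j}.
\end{equation}
Choose such a $\zeta$ for each $N$ and put $S_k=\sum_jb_j^k$. The point $d$ is a right edge if $S_3>0$, a left edge if $S_3<0$, and a merging point if $S_3=0$. Left edges reduce to right edges by a change of sign. Some statements use the alternative
\begin{itemize}
\item[$(H_3)$] $W_N$ is a GUE, or $\max_j|b_j|\to0$.
\end{itemize}

We begin with Tracy--Widom fluctuations. Let $n_+$ be the number of $y_j$ larger than $\zeta$.

\begin{theorem}\label{thmA}
Assume that $S_3>0$ and
\begin{equation}\label{condA}
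S_4^{1/4}=o\big(S_3^{1/3}\big).
\end{equation}
Then the points $(\lambda_j-d)/S_3^{1/3}$ converge to the Airy point process. Moreover, for each $k$, the vector
\[
S_3^{-1/3}\,(\lambda_{n_++1}-d,\dots,\lambda_{n_++k}-d)
\]
converges to the GUE Tracy--Widom law of the $k$ largest eigenvalues. Conversely, under $(H_3)$, the convergence of these points to the Airy point process implies \eqref{condA}.
\end{theorem}

At the edges considered in \cite[Theorem 1.1]{CP} one has $\max|b_j|=O(N^{-1/2})$ and $S_3\asymp N^{-1/2}$, so \eqref{condA} holds. The assumption of \cite{NV} reads $\sum|b_j|^5=O(N^{-3/2})$. We next turn to merging points.

\begin{theorem}\label{thmP}
If $\max_j|b_j|+|S_3|^{1/3}=o(S_4^{1/4})$, then the points $(\lambda_j-d)/S_4^{1/4}$ converge to the Pearcey process. Under $(H_3)$ this condition is also necessary.
\end{theorem}

To say what happens when these conditions fail, we need some notation.

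\begin{definition}
Let $\cH$ be the set of functions
\begin{equation}\label{class}
h(s)=c_0+c_1s+c_2s^2-c_3s^3+\frac ms+\sum_j\frac{s^3}{a_j^3(s-a_j)}
\end{equation}
such that $\Im h(s_0)>0$ for some $s_0\in\C^+$. Here $c_0,c_1,c_2\in\R$, $c_3\ge0$, $m\ge0$ is an integer, and $(a_j)$ is an empty, finite or infinite sequence of nonzero reals with $\sum a_j^{-4}<\infty$. Convergence in $\cH$ is locally uniform convergence on $\C^+$.
\end{definition}

For $h\in\cH$, let $\Phi$ be a real entire function with $\Phi'/\Phi=h$. Let $\Gamma$ be the hyperbola $\{x+iy:\ y^2=1+x^2/3\}$, oriented as the boundary of the region between its two branches. With $s_0=\xi_0+iv_0$ as in the definition, set
\begin{equation}\label{kernel}
K_h(x,y)=\frac1{2\pi i}\int_{\bar s_0}^{s_0}e^{(x-y)w}dw+\frac1{(2\pi i)^2}\int_{\xi_0+v_0\Gamma}dz\int_{\xi_0+i\R}dw\,\frac{\Phi(w)}{\Phi(z)}\frac{e^{xz-yw}}{w-z}.
\end{equation}
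We shall see that $K_h$ does not depend on $s_0$ and is the kernel of a determinantal point process $\cP_h$. Moving the contours, one recognizes the Airy process for $h=s^2$, the Pearcey process for $h=-s^3$, and the $k\times k$ GUE of \cite[Theorem 1.2]{CP} for $h=s+k/s$.

Consider the largest eigenvalues, be they outliers or not. Take for $\zeta$ the solution of \eqref{zeta} larger than $y_1$, and put $\theta^N_j=b_j/S_3^{1/3}$, with $\theta_j^N=0$ for $j>N$. The sequence $\theta^N$ lies in the set $\nabla=\{\theta_1\ge\theta_2\ge\dots\ge0:\ \sum\theta_j^3\le1\}$, which is compact for coordinatewise convergence. For $\theta\in\nabla$ define
\[
h_\theta(s)=s^2-\sum_j\frac{\theta_j^4s^3}{1+\theta_js}\in\cH .
\]

\begin{theorem}\label{thmT}
Assume $(H_3)$.
\begin{itemize}
\item[(i)] If $\theta^N\to\theta$, then $S_3^{-1/3}(\lambda_1-d,\dots,\lambda_k-d)$ converges to the $k$ largest points of $\cP_{h_\theta}$, missing points being placed at $-\infty$. The largest point is finite. Hence $(\lambda_1-d)/S_3^{1/3}$ is always tight.
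\item[(ii)] The eigenvalue $\lambda_1$ can be centred and scaled so as to converge to the GUE Tracy--Widom law if and only if $b_1^3/\sum_jb_j^3\to0$.
\end{itemize}
\end{theorem}

\begin{remark}
The condition in (ii) implies $b_1\to0$, so it is sufficient for every Wigner matrix. It holds, for instance, whenever the multiplicity of $y_1$ tends to infinity, however slowly and whatever the other eigenvalues are. Thus no condition on the limiting measure $\nu$ is necessary for Tracy--Widom fluctuations. When the $y_j$ form an arithmetic progression, (i) gives the law found in \cite{Ra} and shows that it is a probability distribution, which was left open there.
\end{remark}

Finally, let $E=E_N$ be any real numbers. The map $H$ has an inverse $\omega:\C^+\to\C^+$, see Section \ref{sec2}. Define the \emph{local spacing} $\sigma=\sigma(E)$ and a function $h_E$ by
\begin{equation}\label{sigma}
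\sigma\,\Im\omega(E+i\sigma)=1,\qquad h_E(s)=\frac{H(\xi+s/\sigma)-E}{\sigma},\qquad \xi=\Re\omega(E+i\sigma).
\end{equation}
Then $h_E\in\cH$, $h_E(i)=i$ and $h_E'(i)=\sigma^{-2}H'(\omega(E+i\sigma))$.

\begin{theorem}\label{thmC}
Assume that $W_N$ is a GUE or that $\sigma\to0$, and consider the points $(\lambda_j-E)/\sigma$.
\begin{itemize}
\item[(i)] They converge to the sine process of density $1/\pi$ if and only if $|h_E'(i)|\to\infty$.
\item[(ii)] If $h_E'(i)$ is bounded, the sequence $(h_E)$ is relatively compact in $\cH$. If $h_E\to h$, the points converge to $\cP_h$, which is almost surely empty only when $h$ is affine.
\item[(iii)] Every $h\in\cH$ occurs: there are $A_N$, $E_N$ and $\vs_N\to0$ such that the points $(\lambda_j-E_N)/\vs_N$ converge to $\cP_h$ for all $W_N$ satisfying $(H_1)$.
\end{itemize}
\end{theorem}

\begin{remark}
The conditions $\max|b_j|\to0$ and $\sigma\to0$ cannot be replaced by a small constant bound. If $A_N=t\sqrt Ne_1e_1^*$ with $t>1$, then $b_1^2\to1-t^{-2}$, and the limiting law of $\lambda_1$ depends on the law of the entries \cite{CDF}. We do not describe this non-universal regime for non-Gaussian entries. Nor do we treat real symmetric matrices, or prove in general that $\cP_h$ determines $h$ up to translation.
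\end{remark}

The paper is organized as follows. Section \ref{sec2} deals with the free convolution and the class $\cH$. Its main point is that one fixed pair of contours serves for every deformation and every energy. Section \ref{sec3} compares a Wigner matrix with the GUE, with errors that are powers of $\sigma$ and do not involve $N$. The theorems are proved in Section \ref{sec4}.

\section{The free convolution and its local limits}\label{sec2}

\subsection{The subordination function}

We use the following result of Biane \cite{Bi}. The set of $\omega\in\C^+$ with $\Im H(\omega)>0$, that is, with $\sum|\omega-y_j|^{-2}<1$, is mapped conformally onto $\C^+$ by $H$. The inverse map is $\omega(z)=z-\int\rho(x)(z-x)^{-1}dx$.

\begin{lemma}\label{harnack}
(i) The function $v(\eta)=\Im\omega(E+i\eta)$ is increasing and $v(\eta)/\eta$ is decreasing. In particular $\sigma(E)$ is well defined.

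(ii) If $z,z'\in\C^+$ are at hyperbolic distance at most $\log L$ and $y\in\R$, then $\Im\omega(z')/\Im\omega(z)$ and $|\omega(z')-y|/|\omega(z)-y|$ lie in $[1/L,L]$.
\end{lemma}

\begin{proof}
We have $v'=\Re(1/H'(\omega))>0$, since $\Re H'(\omega)\ge1-\sum|\omega-y_j|^{-2}>0$. The integral formula gives the claim on $v/\eta$. For (ii), apply Harnack's inequality to the positive harmonic functions $\Im\omega$ and $\Im\omega/|\omega-y|^2$.
\end{proof}

\subsection{The class $\cH$}

Call $h$ \emph{finite} if $h(s)=c+\tau s+\sum_{j\le n}(s-a_j)^{-1}$ with $c,a_j$ real and $\tau>0$. The finite functions are exactly the functions
\begin{equation}\label{finite}
h_{E,\xi,\vs}(s)=\vs^{-1}\big(H(\xi+s/\vs)-E\big),
\end{equation}
as $A$, $E$, $\xi$ and $\vs>0$ vary, with $\tau=\vs^{-2}$ and $a_j=\vs(y_j-\xi)$. The class $\cH$ is invariant under the \emph{affine changes} $h\mapsto v(h(\xi+v\,\cdot)-e)$, with $v>0$ and $\xi,e\in\R$.

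From now on $(a_j)$ lists all the poles of $h$, including $0$, repeated according to their residues. Then \eqref{class} is equivalent to
\begin{equation}\label{repr}
h(s)=P(s)+\sum_j\frac{(1+s^2)^2}{(1+a_j^2)^2(s-a_j)},
\end{equation}
where $P$ is a real polynomial of degree at most $3$ whose coefficient of $s^3$ is $-\Lambda(h)$, with
\[
\Lambda(h)=c_3+\sum_j(1+a_j^2)^{-2}.
\]
Indeed, corresponding terms of the two series differ by a cubic polynomial with coefficients $O(a_j^{-4})$ and leading coefficient $(1+a_j^2)^{-2}$. The polynomial $P$ is determined by $P(i)=h(i)$ and $P'(i)=h'(i)$.

\begin{lemma}\label{compact}
(i) One has $\Lambda(h)+\sup_{|s-i|\le1/2}|h(s)|\le C(|h(i)|+|h'(i)|)$.

(ii) If $h_n\in\cH$ and $h_n(i)$, $h_n'(i)$ are bounded, a subsequence converges to a function of the form \eqref{class}. Along it the poles converge vaguely, and the convergence is locally uniform away from the limiting poles.

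(iii) Every $h\in\cH$ is a limit of finite functions with $\tau\to\infty$.
\end{lemma}

\begin{proof}
Part (i) follows from \eqref{repr}. In (ii), $P_n$ and $\Lambda(h_n)$ are bounded, so along a subsequence $P_n$ and the configurations of poles converge. On compact sets, the poles with $|a_j|>R$ contribute $O(1/R)$ to \eqref{repr}. Fatou's lemma gives $c_3\ge0$ in the limit.

For (iii), first truncate the series in \eqref{class}. It remains to approximate a polynomial $c_2s^2-c_3s^3$ modulo real affine functions. This is achieved by $k_+/(s-a)+k_-/(s+a)$ with $k_\pm=\lfloor(c_3a^4+a^{7/2}\mp c_2a^3)/2\rfloor$ and $a\to\infty$. The approximants eventually have positive imaginary part at $s_0$, which means $\tau>\sum|s_0-a_j|^{-2}\ge ca^{3/2}$.
\end{proof}

By an affine change we may always assume that $h(i)=i\kappa$ with $\kappa>0$, and take $s_0=i$.

\begin{lemma}\label{contour}
There is a function $c$ on $i\R\cup\Gamma$, positive except at $\pm i$, where it vanishes, with the following property. If $h\in\cH$, $h(i)=i\kappa$ with $\kappa>0$, and $|\Phi(i)|=1$, then for $w\in i\R$ and $z\in\Gamma$,
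\[
|\Phi(w)|\le e^{\kappa(1-|w|^2)/2-\Lambda(h)c(w)},\qquad|\Phi(z)|^{-1}\le e^{-\kappa(\Re z)^2/3-\Lambda(h)c(z)}.
\]
\end{lemma}

\begin{proof}
By Lemma \ref{compact} we may assume that $h$ is finite. Then
\[
h(s)=\kappa s+(1+s^2)\sum_j\frac1{(1+a_j^2)(s-a_j)},
\]
because the difference of the two sides is real, affine and zero at $i$. On $i\R\cup\Gamma$ the number $s+s^3/3=i\varpi$ is purely imaginary. Along these curves $(1+s^2)ds=i\,d\varpi$, and therefore
\[
d\Big(\log|\Phi(s)|-\kappa\Re\frac{s^2}2\Big)=\sum_j\frac{\Im s}{(1+a_j^2)|s-a_j|^2}\,d\varpi .
\]
By symmetry we only consider $\Im s>0$. The sum is then at least $\Lambda(h)\Im s/(1+|s|^2)$. For $s=it$ we have $\varpi=t-t^3/3$, which decreases as $t$ moves away from $1$. For $s=x+iy\in\Gamma$ we have $\varpi=y(2/3+8x^2/9)$, which increases with $|x|$, and $\Re s^2/2=x^2/3-1/2$. Integrating from $i$ gives both bounds.
\end{proof}

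\section{Comparison of a deformed Wigner matrix with the deformed GUE}\label{sec3}

\subsection{Two preliminary results}

We write $\|\cdot\|_p$ for the Schatten norms, and regard a vector as a square matrix with one nonzero column. Constants may depend on the moment bounds in $(H_1)$, but never on $N$ or $A$. For $z\in\C^+$ and $\omega=\omega(z)$, set
\[
G=(z-A-W)^{-1},\quad B=(\omega-A)^{-1},\quad\eta=\Im z,\quad v=\Im\omega,\quad\Psi=\sqrt{v/\eta}.
\]
Thus $z=\omega+\Tr B$, $\eta=v(1-\|B\|_2^2)$, $\|B\|_2\le1$ and $\|B\|\le1/v$. The matrices $G$ and $B$ are normal, and they satisfy the Ward identities $\eta G^*G=-\Im G$ and $vB^*B=-\Im B$.

\begin{proposition}\label{local}
Let $\epsilon,D>0$. Assume that $v\ge v_0(\epsilon,D)$ and $v\eta\ge v^{2\epsilon}$. Let $\cR$ be a deterministic family of at most $v^D$ matrices. Then, with probability at least $1-v^{-D}$, one has $|\Tr(G-B)|\le v^\epsilon/\eta$ and, for all $R,R'\in\cR$,
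\[
\max\big(\|R^*(G-B)R'\|_2,\ |\Tr R^*(G-B)R'|\big)\le v^\epsilon\,\Psi\,\|BR\|_2\|BR'\|_2 .
\]
\end{proposition}

This local law is close to that of \cite{CEH}. What matters here is that the large parameter is $v$ and not $N$, since $v$ may grow arbitrarily slowly. The proof follows the characteristics of the Burgers equation, an idea used in \cite{HL,SW,EHR}. We apply it directly to the matrices $\sqrt t\,W$.

\begin{proposition}\label{compare}
Let $W$ and $W'$ satisfy $(H_1)$, let $E\in\R$, $\sigma=\sigma(E)$ and $\Lambda=\Lambda(h_E)$. Let $\varphi$ be a real function with $\varphi'$ in a fixed bounded subset of $C_c^\infty(\R)$. Then, for every $\epsilon>0$,
\[
\Big|\E e^{i\Tr\varphi((A+W-E)/\sigma)}-\E e^{i\Tr\varphi((A+W'-E)/\sigma)}\Big|\le C_\epsilon\,\sigma^{1-\epsilon}(1+\Lambda).
\]
If the variables in $(H_1)$ have the same third moments for $W$ and $W'$, and their fourth moments differ by $O(\sigma)$, then the factor $1+\Lambda$ can be omitted.
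\end{proposition}

The second assertion is a dimension-free form of the four moment theorem \cite{TV,EY}.

\subsection{Technical lemmas}

Write $W=\sum_\alpha X_\alpha V_\alpha$, where the $X_\alpha$ are the variables in $(H_1)$ and the $V_\alpha$ are the matrices $e_ie_i^*$, $(e_ie_j^*+e_je_i^*)/\sqrt2$ and $\sqrt{-1}\,(e_ie_j^*-e_je_i^*)/\sqrt2$. Then $\sum_\alpha V_\alpha ZV_\alpha=(\Tr Z)I$ for every matrix $Z$. Let $\partial_\alpha$ be the derivative in the direction $V_\alpha$.

For $J\subset\{1,\dots,N\}$, let $P_J$ be the coordinate projection and $\beta_J=\|BP_J\|_2$. We partition $\{1,\dots,N\}$ into at most $v^6+1$ \emph{blocks} $J$. Each index with $\beta_i\ge v^{-3}$ forms a block by itself, and the other indices are grouped greedily into blocks with $\beta_J^2\le2v^{-6}$. For $v\ge2$, all blocks satisfy $\beta_J\le1/v$, and $\sum_J\beta_J^2\le1$.

\begin{lemma}\label{ranktwo}
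Let $M$ be Hermitian, $z\notin\R$, $G=(z-M)^{-1}$ and $V=V_\alpha$. Write $\delta(x)=\det(1-xVG)=1-\sft x+\sfd x^2$. For real $x$,
\[
G^x:=(z-M-xV)^{-1}=G+\Big(x-\frac{x^3\sfd}{\delta(x)}\Big)GVG+\Big(x^2+\frac{x^3(\sft-x\sfd)}{\delta(x)}\Big)GVGVG .
\]
If the entries of $G$ are bounded by $g$, then $|\delta(x)|^{-1}\le C(1+x^2g/|\Im z|)^2$.
\end{lemma}

\begin{proof}
Let $G_0$ be the submatrix of $G$, of size at most two, on the indices that carry $V$. Then $G^x-G=xG(1-xVG_0)^{-1}VG$. The Cayley--Hamilton theorem gives $(1-xVG_0)^{-1}=(1-x\sft+xVG_0)/\delta(x)$, and the formula follows. If $|x|g\le1/4$, then $|\delta(x)|\ge1/2$. Otherwise use $|x|\le4x^2g$ and $|\delta(x)|^{-1}=|\det(1+xVG^x)|\le(1+|x|/|\Im z|)^2$.
\end{proof}

Fix an integer $n$, which will be taken large. For a smooth function $f$ on Hermitian matrices, with bounded derivatives, set
\[
\cE_kf(Y)=\sup_{r\ge1}\ r^{-n}\sum_\alpha\sup_{|x|\le r}|\partial_\alpha^kf(Y+xV_\alpha)|.
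\]
Given independent $W$ and $W'$, let $W^\tau$ be obtained by choosing, independently for each $\alpha$, the coordinate $X_\alpha$ with probability $\tau$ and $X'_\alpha$ otherwise. Put $\mu_{k,\alpha}=\E X_\alpha^k-\E (X'_\alpha)^k$.

\begin{lemma}\label{taylor}
For $0<t,\tau<1$, with constants depending on $n$,
\begin{align}
\frac d{dt}\E f(\sqrt tW)&=\frac12\sum_\alpha\E\,\partial_\alpha^2f(\sqrt tW)+O\big(\E\,\cE_3f(\sqrt tW)\big),\label{T1}\\
\frac d{d\tau}\E f(W^\tau)&=\frac16\sum_\alpha\mu_{3,\alpha}\,\E\,\partial_\alpha^3f(W^\tau)+O\big(\E\,\cE_4f(W^\tau)\big).\label{T2}
\end{align}
If all $\mu_{3,\alpha}$ vanish, the left side of \eqref{T2} is $O(\max_\alpha|\mu_{4,\alpha}|\,\E\,\cE_4f(W^\tau)+\E\,\cE_5f(W^\tau))$.
\end{lemma}

\begin{proof}
Let $Y$ be $\sqrt tW$ or $W^\tau$, and let $Y^\alpha$ be $Y$ with its coordinate $\alpha$ set to zero. The two derivatives are
\[
\frac1{2\sqrt t}\sum_\alpha\E[X_\alpha\partial_\alpha f(Y)]\quad\text{and}\quad\sum_\alpha\E[f(Y^\alpha+X_\alpha V_\alpha)-f(Y^\alpha+X'_\alpha V_\alpha)].
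\]
Expand around $Y^\alpha$, use independence, and then move the main term back from $Y^\alpha$ to $Y$. The variable $\xi=1+|X_\alpha|+|X'_\alpha|$ is independent of $Y^\alpha$, and each error of order $k$ is bounded by a constant times
\[
\E\Big[\xi^5\sup_{|x|\le\xi}|\partial_\alpha^kf(Y^\alpha+xV_\alpha)|\Big]\le C\sum_{r=1,2,4,\dots}r^{-n-1}\,\E\sup_{|x|\le r}|\partial_\alpha^kf(Y^\alpha+xV_\alpha)| .
\]
The coordinate $\alpha$ of $Y$ lies in $[-2,2]$ with probability at least $3/4$, independently of $Y^\alpha$. So the last expectation is at most $\frac43\E\sup_{|x|\le r+2}|\partial_\alpha^kf(Y+xV_\alpha)|$. Now sum over $\alpha$ and $r$.
\end{proof}

\subsection{Proof of Proposition \ref{local}}

Add the matrices $P_J$ to $\cR$, and normalize so that $\|BR\|_2=1$ for all $R\in\cR$. Put $U=v^\epsilon$, so that $U^2\le v\eta$ and $U\Psi\le v$. For $t\in[0,1]$ let
\[
z_t=\omega+t\Tr B,\qquad\eta_t=\Im z_t\ge\eta,\qquad\Psi_t^2=v/\eta_t=(1-t\|B\|_2^2)^{-1}.
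\]
Since $1\le\Psi_t^2\le\min(\Psi^2,(1-t)^{-1})$, we have $\int_0^1\Psi_t^2dt\le1+2\log v$.

In this proof $G=(z_t-A-Y)^{-1}$ is a function of $t$ and of a Hermitian matrix $Y$. Let $\ell$ run over the following linear maps, with values in Hilbert spaces:
\[
\ell_0(Z)=\eta_t\Tr Z,\qquad\ell_{R,R'}(Z)=\Psi^{-1}(R^*ZR',\ \Tr R^*ZR'),\quad R,R'\in\cR .
\]
For a large integer $p$, set
\[
\vartheta_\ell=\ell(G-B),\qquad Q_\ell=U^{-2p}(U+\|\vartheta_\ell\|^2)^p,\qquad Q=\sum_\ell Q_\ell,\qquad f_t(Y)=\chi(Q).
\]
Here $\chi$ is smooth, concave and nondecreasing, with $\chi(x)=x$ on $[0,1]$ and $\chi$ constant on $[2,\infty)$. The $k$th differential of $Q_\ell$ with respect to $\vartheta_\ell$ has norm at most $CU^{-k/2}Q_\ell$. We shall prove the deterministic bounds
\begin{equation}\label{lyap}
\cL f_t\le CU^{-1/2}\Psi_t^2f_t,\qquad\cE_3f_t\le CU^{-1/2}\Psi_t^2f_t,\qquad\text{where }\cL=\partial_t+\tfrac12\sum_\alpha\partial_\alpha^2 ,
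\end{equation}
with $C$ and $n$ depending on $p$. At $t=0$ and $Y=0$ we have $G=B$. Hence \eqref{T1}, \eqref{lyap} and Gronwall's lemma give, for large $v$,
\[
\P(Q\ge1)\le\E f_1(W)\le2(1+|\cR|^2)U^{-p}.
\]
This is at most $v^{-D}$ for large $p$. On $\{Q<1\}$ all $\|\vartheta_\ell\|$ are at most $U$, which is the proposition.

\paragraph{Step 1: a priori bounds.} Suppose that $\|\vartheta_\ell\|\le LU$ for all $\ell$, with $L\ge1$, and let $\lesssim$ hide factors $CL^C$. Then $R^*(G-B)R'$ has trace and Hilbert--Schmidt norm at most $Lv$. Using the Ward identities and the matrices $P_J/\beta_J$, we get
\begin{equation}\label{apriori}
\|GR\|_2^2+\|G\|_2^2\lesssim\Psi_t^2,\quad\|R^*Ge_i\|+\|e_i^*GR\|\lesssim1,\quad|G_{ij}|\lesssim\frac1v,\quad\sum_i|G_{ii}|^2\lesssim1 .
\end{equation}
For the last bound, note that $\sum_i|(G-B)_{ii}|^2\le L^2v^2\sum_J\beta_J^4\le L^2$.

Let $s_{ij}=\|\ell(Ge_ie_j^*G)\|$. For $\ell_0$ this is $\eta_t|(G^2)_{ji}|$, and for $\ell_{R,R'}$ it is at most $\sqrt2\,\Psi^{-1}\|R^*Ge_i\|\|e_j^*GR'\|$. In both cases \eqref{apriori} and the Ward identity give $s_{ij}\lesssim1$ and $\sum s_{ij}^2\lesssim\Psi_t^2$. If $V_\alpha$ is carried by $\{i,j\}$, then
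\[
e_{\alpha\ell}:=\|\ell(GV_\alpha G)\|+\|\ell(GV_\alpha GV_\alpha G)\|\lesssim s_{ij}+s_{ji}+s_{ii}|G_{jj}|+s_{jj}|G_{ii}| .
\]
Moreover $|\sft_\alpha|\le|G_{ij}|+|G_{ji}|$ and $|\sfd_\alpha|\le|G_{ii}G_{jj}|+|G_{ij}G_{ji}|$. Thus
\begin{equation}\label{ebounds}
e_{\alpha\ell}+|\sft_\alpha|+|\sfd_\alpha|\lesssim1,\qquad\sum_\alpha\big(e_{\alpha\ell}^2+|\sft_\alpha|^2+|\sfd_\alpha|^2\big)\lesssim\Psi_t^2 .
\end{equation}

\paragraph{Step 2: the first bound in \eqref{lyap}.} We may assume $Q\le2$, so that Step 1 applies with $L=2$. By concavity, $\cL f_t\le\chi'(Q)\cL Q$. By \eqref{ebounds}, the second differential of $Q_\ell$ contributes at most $CU^{-1}\Psi_t^2Q_\ell$ to $\cL Q_\ell$.

To treat the first differential, note that $\cL G=\Delta G^2$, where $\Delta=\Tr(G-B)$ and $|\Delta|\le2U/\eta_t$. Therefore
\[
\|\cL\vartheta_{\ell_{R,R'}}\|\le\frac{CU\Psi_t^2}{\eta_t\Psi}\le C\Psi_t^2 ,
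\]
which contributes at most $CU^{-1/2}\Psi_t^2Q_\ell$. For the trace we have $\cL\vartheta_{\ell_0}=a\vartheta_{\ell_0}$ with $a=\dot\eta_t/\eta_t+\Tr G^2$. Since $\dot\eta_t=\Im\Tr B$ and $|\Tr G^2|\le-\Im\Tr G/\eta_t$,
\[
\Re a\le|\Delta|/\eta_t\le2U\Psi_t^2/(v\eta_t)\le2\Psi_t^2/U .
\]
Only $\Re a$ enters the derivative of $Q_{\ell_0}$, so this contributes at most $CU^{-1}\Psi_t^2Q_{\ell_0}$.

\paragraph{Step 3: the second bound in \eqref{lyap}.} Fix $r\ge1$, and let $\lesssim$ now hide factors $Cr^C$. The sum defining $\cE_3f_t(Y)$ vanishes unless $Q\le2$ at some matrix $Y+xV_\alpha$ with $|x|\le r$. In that case, apply Step 1 and Lemma \ref{ranktwo} at this matrix, recalling that $v\eta_t\ge1$. We find that each $\vartheta_\ell$ changes by $\lesssim1$ when we return to $Y$. Hence $Q(Y)\lesssim1$, and Step 1 applies at $Y$ with $L=Cr^C$.

Now use Lemma \ref{ranktwo} at $Y$. For every $\alpha$ and $|x|\le r$, at the matrix $Y+xV_\alpha$ we have $Q_\ell\lesssim Q_\ell(Y)$ and
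\[
\|\partial_\alpha\vartheta_\ell\|+\|\partial_\alpha^2\vartheta_\ell\|\lesssim e_{\alpha\ell},\qquad\|\partial_\alpha^3\vartheta_\ell\|\lesssim e_{\alpha\ell}(|\sft_\alpha|+|\sfd_\alpha|),
\]
where the right sides are evaluated at $Y$. The chain rule and the Cauchy--Schwarz inequality in $\ell$ give
\[
|\partial_\alpha^3f_t(Y+xV_\alpha)|\lesssim U^{-1/2}\sum_\ell Q_\ell(Y)\,e_{\alpha\ell}\big(e_{\alpha\ell}+|\sft_\alpha|+|\sfd_\alpha|\big).
\]
Sum over $\alpha$ using \eqref{ebounds}, and note that $Q(Y)\lesssim f_t(Y)$. This proves the bound for large $n$. \qed

\subsection{Proof of Proposition \ref{compare}}

We may assume that $\sigma$ and $\epsilon$ are small. Take $z=E+i\eta$ with $\eta=\sigma^{1-4\epsilon}$. Since $\Lambda=\sigma^{-4}\sum|\omega(E+i\sigma)-y_j|^{-4}$, Lemma \ref{harnack} gives
\[
\sigma^{-1}\le v\le\sigma^{-1-4\epsilon},\qquad v\eta\ge v^{2\epsilon},\qquad\|B\|_4^4\le\sigma^{4-16\epsilon}\Lambda .
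\]
Let $M=A+W^\tau$ and $G=(z-M)^{-1}$. In this proof $\lesssim$ hides constants and powers, with absolute exponents, of $\sigma^{-\epsilon}$, of $r$, and of $|\Im w|^{-1}$ for the variable $w$ introduced below.

\paragraph{Step 1: the good event.} Let $\Omega$ be the event of Proposition \ref{local}, with $D$ large, for a family $\cR$ made of the $P_J$ and of $O(v^6)$ matrices specified in Step 4. On $\Omega$,
\begin{equation}\label{good}
\eta\|GR\|_2^2\le2v\|BR\|_2^2,\qquad\|R^*(G-B)R'\|_2\le v\|BR\|_2\|BR'\|_2 .
\end{equation}
Put $g_i=|G_{ii}|$ and $\gamma_i=\sqrt\eta\,\|Ge_i\|$, so that $\gamma_i^2\le g_i$, and
\[
o_{ij}=|G_{ij}|+|G_{ji}|+\gamma_i\gamma_j,\qquad u_{ij}=(o_{ij}^2+g_ig_j)^{1/2},\qquad c_{ij}=\gamma_i\gamma_jo_{ij}+\gamma_i^2g_j+\gamma_j^2g_i .
\]
Then $\gamma_i\gamma_ju_{ij}\le c_{ij}\le2u_{ij}^2$. Let $\Theta^2=v^2\sum_J\beta_J^4$. We have $\Theta\le1$. Since $\sum_J\beta_J^4\le\|B\|_4^4+2v^{-6}$, we also have $\Theta^2\lesssim\sigma^2(1+\Lambda)$. By \eqref{good}, on $\Omega$,
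\begin{equation}\label{block}
\sum_{i\in J}\gamma_i^2\le2v\beta_J^2,\qquad\sum_{i\in J}|(G-B)_{ii}|^2\le v^2\beta_J^4,\qquad|G_{ij}|\le\frac2v .
\end{equation}
Hence $\sum g_i^2\le4$, $\sum\gamma_i^4\le4\Theta^2$, $\sum\gamma_i^2\le2v$ and $\sum_jo_{ij}^2\lesssim\gamma_i^2/\sigma$. It follows that
\begin{equation}\label{sums}
u_{ij}\lesssim\sigma,\qquad\sum_{ij}\gamma_i^2o_{ij}^2\lesssim\frac{\Theta^2}\sigma,\qquad\sum_{ij}c_{ij}^2\lesssim\Theta^2,\qquad\sum_{ij}u_{ij}^4\lesssim1 .
\end{equation}

\paragraph{Step 2: the observable.} Let $\varphi_0(x)=\log\frac{4+x^2}{1+x^2}$ and $\tilde\varphi=i\varphi-\sigma\varphi_0$. Set $T=\Tr\tilde\varphi((M-E)/\sigma)$ and $f=e^T$. We have
\[
c\sigma^2\|G\|_2^2\le\Tr\varphi_0((M-E)/\sigma)\le C\eta^2\|G\|_2^2 ,
\]
and the right side is $\lesssim1$ on $\Omega$. So replacing $i\varphi$ by $\tilde\varphi$ changes the expectations by $\lesssim\sigma$, and it suffices to bound $\frac d{d\tau}\E f$. By interlacing, a perturbation of rank two changes $\Tr\varphi_0$ by $O(1)$. Thus, for all $\alpha$ and $x$,
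\begin{equation}\label{damp}
|f(W^\tau+xV_\alpha)|\le C\exp(-c\sigma^3\|G\|_2^2).
\end{equation}

By the Helffer--Sj\"ostrand formula for $\varphi'$ and partial fractions for $\varphi_0'$, we can write $\tilde\varphi'(x)=\int(w-x)^{-1}m(dw)$. Here $m$ is a complex measure with bounded support, and $\int|\Im w|^{-k}d|m|\le C_k$ for every $k$. As $\tilde\varphi'(x)=O(x^{-2})$, we have $\int dm=0$. With $G_w=(E+\sigma w-M)^{-1}$,
\begin{equation}\label{derT}
\partial_\alpha^kT=(k-1)!\int\Tr(G_wV_\alpha)^k\,m(dw).
\end{equation}
By functional calculus, $\sfD_w:=G_w-G=G^*Z_wG$ with $\|Z_w\|\le C\eta^2/(\sigma|\Im w|)\lesssim\eta$. In particular $|(\sfD_w)_{ij}|\lesssim\gamma_i\gamma_j$.

\paragraph{Step 3: orders four and five.} Let $V_\alpha$ be carried by $\{i,j\}$, and write $u=u_{ij}$, $c=c_{ij}$. Let $\delta_w,\sft_w,\sfd_w$ be the quantities of Lemma \ref{ranktwo} for $G_w$. Then
\[
|\sft|+|\sft_w|\lesssim u,\qquad|\sfd|+|\sfd_w|\lesssim u^2,\qquad|\sft_w-\sft|\lesssim c/u,\qquad|\sfd_w-\sfd|\lesssim c .
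\]
On $\Omega$, Lemma \ref{ranktwo} gives $|\delta(x)|^{-1}+|\delta_w(x)|^{-1}\lesssim1$ for $|x|\le r$. Since $\int dm=0$,
\[
\partial_\alpha^kT(W^\tau+xV_\alpha)=-\int\partial_x^k\big(\log\delta_w(x)-\log\delta(x)\big)\,m(dw).
\]
Now $\partial_x^k\log\delta$ is a linear combination of the products $(\delta'/\delta)^{k-2l}(\delta''/\delta)^l$. Hence $|\partial_\alpha^kT|\lesssim cu^{k-2}\le2u^k$ for $1\le k\le5$, and so $|\partial_\alpha^kf|\lesssim|f|\,cu^{k-2}$. By \eqref{sums} and the Cauchy--Schwarz inequality,
\begin{equation}\label{order45}
\cE_4f\lesssim\Theta,\qquad\cE_5f\lesssim\sigma\Theta\qquad\text{on }\Omega .
\end{equation}

\paragraph{Step 4: order three.} We claim that, on $\Omega$,
\begin{equation}\label{order3}
\Big|\sum_\alpha\mu_{3,\alpha}\partial_\alpha^3f\Big|\lesssim\sigma(1+\Lambda).
\end{equation}
Insert \eqref{derT} in $\partial_\alpha^3f=f\,(\partial_\alpha^3T+3\partial_\alpha T\partial_\alpha^2T+(\partial_\alpha T)^3)$, and replace each $G_w$ by $G+\sfD_w$. The terms without a factor $\sfD$ vanish, because $\int dm=0$. Each remaining term is a product of three matrix entries, in which $i$ and $j$ both occur three times as an index.

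If all three entries are in position $(i,j)$ or $(j,i)$, which includes the case $i=j$, the sum is $\lesssim\sum\gamma_i\gamma_jo_{ij}^2\lesssim\Theta^2/\sigma$. Otherwise, write $G_{ii}=B_{ii}+(G-B)_{ii}$ in the diagonal entries. We are left with a bounded number of sums
\[
\Sigma=\sum_{ij}\kappa_{ij}\,x_i\,x'_j\,Y_{ij},
\]
where the $\kappa_{ij}$ are bounded, deterministic and independent of $w$, and $Y$ is $G$ or some $\sfD_w$. Each of the vectors $x,x'$ is either the diagonal of $B$ or is \emph{small}, meaning the diagonal of $G-B$ or of some $\sfD_w$. By \eqref{block}, a small vector has norm $\lesssim v\beta_J^2$ on each block, and hence total norm $\lesssim\Theta$. Also $\|Y\|_2\lesssim1/\sigma$. There are three cases.

If $x$ and $x'$ are both small, then $|\Sigma|\lesssim\Theta^2/\sigma$.

Suppose that $x$ is small and $x'_j=B_{jj}$; the opposite case is symmetric. Then $\Sigma=\sum_ix_i\,e_i^*Y\mathbf r_i$, where $\mathbf r_i=\sum_j\kappa_{ij}B_{jj}e_j$ is deterministic and $\|\mathbf r_i\|\le C$. For each $i$ with $\beta_i\ge v^{-3}$, put $\mathbf r_i$ in $\cR$. For these $i$, \eqref{good} gives $|e_i^*Y\mathbf r_i|\lesssim\beta_i+v\beta_i\|B\mathbf r_i\|\lesssim\beta_i$, so they contribute $\lesssim\Theta$. On the remaining indices $x$ has norm $\lesssim v^{-2}$, so they contribute $\lesssim v^{-2}\|Y\|_2\lesssim\sigma$.

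If $x$ and $x'$ are both the diagonal of $B$, then $Y=\sfD_w$, and $\Sigma=\Tr\sfD_wF$ for a deterministic matrix $F$ with $\|F\|_2\le C$. By the singular value decomposition of $BFB^*$, we can write $F=R_1R_2^*$ with $\|BR_1\|_2^2=\|BR_2\|_2^2=\|BFB^*\|_1\le C\|B\|_4^2$. Put $R_1$ and $R_2$ in $\cR$. Then
\[
|\Sigma|\le\|Z_w\|\,\|GR_1\|_2\|GR_2\|_2\lesssim v\|B\|_4^2\lesssim\sigma\sqrt\Lambda .
\]
This proves \eqref{order3}.

\paragraph{Step 5: conclusion.} Outside $\Omega$ we use $\|G_w\|\le(\sigma|\Im w|)^{-1}$. The bounds of Step 3 on $\partial_\alpha^kf$ then remain valid with an additional factor $\sigma^{-C}$. The expansion of Step 4 always gives $|\partial_\alpha^3f|\lesssim|f|\,o_{ij}u_{ij}^2$. Since $\sum(o_{ij}^2+u_{ij}^4)\le C\sigma^{-C}(1+\|G\|_2)^4$, the bound \eqref{damp} yields, deterministically,
\[
\sum_\alpha|\partial_\alpha^3f|+\cE_4f+\cE_5f\le C\sigma^{-C}.
\]
As $\P(\Omega^c)\le\sigma^D$, the complement of $\Omega$ is negligible. Both assertions now follow from Lemma \ref{taylor}, \eqref{order45} and \eqref{order3}, after renaming $\epsilon$. \qed

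\section{Proofs of Theorems \ref{thmA}, \ref{thmP}, \ref{thmT} and \ref{thmC}}\label{sec4}

\subsection{The correlation kernels}

Let $W$ be a GUE and $h=h_{E,\xi,\vs}$. After a change of variables, the formula of Br\'ezin--Hikami and Johansson \cite{BH,Jo} states that the points $(\lambda_j-E)/\vs$ are determinantal with kernel
\begin{equation}\label{joh}
\frac1{(2\pi i)^2}\oint dz\int dw\,\frac{\Phi(w)}{\Phi(z)}\frac{e^{xz-yw}}{w-z}.
\end{equation}
Here $z$ encircles the $a_j$ counterclockwise, and $w$ runs upwards on a vertical line that does not meet the $z$-contour.

For fixed $w$, the sum of the residues at the $a_j$ is an entire function of $w$, so the line may be moved to $\xi_0+i\R$. Replacing the $z$-contour by $\xi_0+v_0\Gamma$ then adds the residue at $z=w$ when $|\Im w|<v_0$, and the first term of \eqref{kernel} cancels it. Hence \eqref{joh} equals $K_h$, for any admissible $s_0$. Producing the sine kernel as such a residue is a standard device, see for instance \cite{CNV1,AL}.

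\begin{proposition}\label{kernels}
(i) If $h_n\to h$ in $\cH$, then $K_{h_n}\to K_h$ locally uniformly.

(ii) If $h_n\in\cH$, $h_n(i)=i\kappa_n$ with $\kappa_n\to1$, and $|h_n'(i)|\to\infty$, then $K_{h_n}(x,y)\to\frac{\sin(x-y)}{\pi(x-y)}$ pointwise and locally boundedly.
\end{proposition}

\begin{proof}
The contours in \eqref{kernel} cross transversally, so $1/(w-z)$ is locally integrable. Lemma \ref{contour} provides a Gaussian majorant, uniformly in $n$. Part (i) follows from Lemma \ref{compact} (ii) by dominated convergence.

In (ii) we must show that the double integral tends to zero, and we may pass to subsequences. Put $\Lambda_n=\Lambda(h_n)$. In \eqref{repr} we have $P_n(s)=\kappa_ns-(1+s^2)(\Lambda_ns+\Lambda_n')$ with $\Lambda'_n$ real, so that
\begin{equation}\label{hprime}
h_n'(i)=\kappa_n+2\Lambda_n-2i\Lambda_n' .
\end{equation}
If $\Lambda_n\to\infty$, the integrand tends to zero almost everywhere by Lemma \ref{contour}.

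If $\Lambda_n$ is bounded, then $|\Lambda_n'|\to\infty$, and we may assume that $h_n+\Lambda_n'(1+s^2)$ converges in $\cH$. The integrands associated with these functions converge in $L^1$. Those associated with $h_n$ are obtained from them by multiplication by $\exp(-i\Lambda_n'(\varpi(w)-\varpi(z)))$, where $\varpi$ is the real function in the proof of Lemma \ref{contour}. The derivative of $\varpi$ vanishes at finitely many points only, so the Riemann--Lebesgue lemma concludes.
\end{proof}

By Hadamard's inequality, locally bounded pointwise convergence of kernels implies the convergence of determinantal processes. With Lemma \ref{compact} (iii), this shows that $K_h$ is independent of $s_0$ and that $\cP_h$ exists for all $h\in\cH$. It also shows that the affine change $h\mapsto v(h(\xi+v\,\cdot)-e)$ acts on $\cP_h$ by $x\mapsto v(x-e)$.

By Lemma \ref{contour}, $K_h$ is entire on $\C^2$ and bounded by $Ce^{C(|x|^2+|y|^2)}$. Moreover
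\begin{equation}\label{rankone}
(\partial_x+\partial_y)K_h(x,y)=-\sfq(x)\sfp(y),\quad\sfq(x)=\frac1{2\pi i}\int\frac{e^{xz}}{\Phi(z)}dz,\quad\sfp(y)=\frac1{2\pi i}\int\Phi(w)e^{-yw}dw,
\end{equation}
with the contours of \eqref{kernel}. By Fourier uniqueness, $\sfp\not\equiv0$. The next two lemmas will give the necessity statements.

\begin{lemma}\label{nonconst}
If $K_h(x,x)$ is constant, then $h$ is affine and $K_h=0$.
\end{lemma}

\begin{proof}
We may take $s_0=i$. By \eqref{rankone}, $\sfq\equiv0$. Hence, for $w\notin\Gamma$,
\[
I(w)=\frac1{2\pi i}\int_\Gamma\frac{e^{x(z-w)}}{\Phi(z)(w-z)}dz
\]
does not depend on $x\in\C$. The choice $x=\epsilon\bar w$, with $\epsilon$ small, gives $|I(w)|\le Ce^{-c|w|^2}/\operatorname{dist}(w,\Gamma)$. The regions above and below $\Gamma$ contain sectors of opening $2\pi/3>\pi/2$, so $I$ vanishes there by the Phragm\'en--Lindel\"of principle. The jump relation then gives $I=-1/\Phi$ between the branches. Thus $K_h=0$ by \eqref{kernel}. Also $\Phi$ has no zeros and $|\Phi|\to\infty$ at both ends of $\R$, which forces $c_3=c_2=0$.
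\end{proof}

\begin{lemma}\label{ident}
Let $h_0$ be $s^2$ or $-s^3$. If $h\in\cH$ and $\cP_h=\cP_{h_0}$, then $h(s)=h_0(\pm(s-\beta))$ for some constant $\beta$.
\end{lemma}

\begin{proof}
Write $K=K_h$, $K_0=K_{h_0}$ and $n=\deg h_0$. The functions $\sfp_0,\sfq_0$ of \eqref{rankone} are nonzero solutions of $h_0(-\partial)\sfp_0=y\sfp_0$ and $h_0(\partial)\sfq_0=x\sfq_0$. So the derivatives of order less than $n$ of either function have no common zero. They are also linearly independent, since no nonzero exponential polynomial solves these equations. We use the classical integrable form \cite{TW1,TW2}
\begin{equation}\label{integrable}
(x-y)K_0(x,y)=\sum_{k+l=n-1}\pm\,\sfq_0^{(k)}(x)\,\sfp_0^{(l)}(y).
\end{equation}
It shows that neither $K_0(x_0,\cdot)$ nor $K_0(\cdot,x_0)$ vanishes identically, for any $x_0\in\C$.

The first three correlation functions determine $K(x,y)K(y,x)$. They also determine the sum and the product of $K(x,y)K(y,u)K(u,x)$ and of the reversed cyclic product. Entire functions form an integral domain, so the cyclic product of $K$ equals that of $K_1$, where $K_1$ is $K_0$ or its transpose. Fixing $u\in\R$, we obtain
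\[
K(x,y)=\frac{g(x)}{g(y)}K_1(x,y),\qquad g(x)=\frac{K(x,u)}{K_1(x,u)} .
\]
As $K$ is entire, $g$ has neither poles nor zeros. It has order at most two, so $g(x)=Ce^{\alpha x^2/2+\beta x}$.

If $\alpha\ne0$, then \eqref{rankone} and \eqref{integrable} show that $(\alpha(x-y)+\partial_x+\partial_y)K_1$ has rank $n\ge2$. This contradicts \eqref{rankone} for $K$. Hence $\alpha=0$, and $e^{\beta y}\sfp(y)$ is a multiple of $\sfp_0$ or of $\sfq_0$. The Fourier transform of the corresponding differential equation is $\Phi'(w)=h_0(\pm(w-\beta))\Phi(w)$.
\end{proof}

We can now state the convergence result on which all the theorems rest. Let $n(x)$ denote the number of rescaled eigenvalues larger than $x$.

\begin{proposition}\label{conv}
Assume that $h_{E,\xi,\vs}\to h\in\cH$, and that $W$ is a GUE or $\vs\to0$. Then the points $(\lambda_j-E)/\vs$ converge to $\cP_h$. Assume moreover that $\cP_h$ has finitely many positive points and that, in the GUE case, some integers $n_+=n_+(N)$ satisfy
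\begin{equation}\label{label}
\lim_{x\to\infty}\limsup_{N\to\infty}\P(n(x)\ne n_+)=0 .
\end{equation}
Then $((\lambda_{n_++j}-E)/\vs)_{1\le j\le k}$ converges to the $k$ largest points of $\cP_h$.
\end{proposition}

\begin{proof}
The Gaussian case follows from Proposition \ref{kernels}. In general, the point $z=E+\vs h_{E,\xi,\vs}(s_0)$ is at bounded hyperbolic distance from $E+i\vs$, and $\omega(z)=\xi+s_0/\vs$. Lemma \ref{harnack} gives first $\sigma(E)\asymp\vs$, and then $\Lambda(h_E)\asymp\sum|s_0-a_j|^{-4}=O(1)$. By Proposition \ref{compare}, whenever $\varphi'\in C_c^\infty$, the characteristic functions of $\Tr\varphi((M-E)/\vs)$ for $W$ and for the GUE differ by $o(1)$.

Taking $\varphi$ with compact support proves the first claim. Next, let $\varphi$ increase from $0$ to $1$ on $[x,x+1]$. Then $\Tr\varphi-n_+$ converges in law to the sum of $\varphi$ over $\cP_h$, for the GUE by \eqref{label}, and hence for $W$. For large $x$ and $N$, with probability close to one, $|\Tr\varphi-n_+|<1$ and no point lies in $[x,x+1]$. So \eqref{label} holds for $W$, and the second claim follows.
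\end{proof}

\subsection{At an arbitrary energy: proof of Theorem \ref{thmC}}

Part (ii) follows from Lemma \ref{compact} (ii), Proposition \ref{conv} and Lemma \ref{nonconst}. Part (iii) follows from Lemma \ref{compact} (iii), \eqref{finite} and Proposition \ref{conv}; all sizes $N$ are obtained by adding very distant poles. The necessity in (i) follows from (ii), since by Lemma \ref{nonconst} no $\cP_h$ has a constant positive density.

Assume now that $L=|h_E'(i)|\to\infty$. For the GUE, apply Proposition \ref{kernels} (ii). If $\sigma\to0$ and $\Lambda(h_E)\le\sigma^{-1/2}$, Proposition \ref{compare} transfers the result to $W$. Passing to subsequences, it remains to treat the case $\Lambda(h_E)>\sigma^{-1/2}$, in which $L\ge\sigma^{-1/2}$ by \eqref{hprime}. As in \cite{Jo,EY}, we introduce a small Gaussian component.

Let $X'_\alpha$ have the law of $X_\alpha$ with probability $1-\sigma$. With probability $\sigma$, let it have the centred two-point law of variance $1$ and third moment $\sigma^{-1}((1-\sigma)^{-3/2}-1+\sigma)\E X_\alpha^3=O(1)$. Let $W^G$ be an independent GUE. The coordinates of $\sqrt{1-\sigma}\,W'+\sqrt\sigma\,W^G$ have the same third moments as those of $W$, and the same fourth moments up to $O(\sigma)$. By Proposition \ref{compare}, it suffices to study $A'+\sqrt\sigma\,W^G$, where $A'=A+\sqrt{1-\sigma}\,W'$.

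Given $A'$, the rescaled eigenvalues have law $\cP_{\tilde h}$, where
\[
\tilde h(s)=\sigma^{-1}(\tilde\xi+s-E)+\Tr(\tilde\xi+s-A')^{-1},\qquad\tilde\xi=\sigma\xi+(1-\sigma)E .
\]
Put $\psi(s)=s+\sigma(1-\sigma)h_E(s)$, $\omega=\xi+s/\sigma$ and $B=(\omega-A)^{-1}$. Then $\tilde\xi+\psi(s)=\omega+(1-\sigma)\Tr B$, and so
\[
\tilde h(\psi(s))=h_E(s)+\Delta(s),\qquad\Delta(s)=\Tr(\tilde\xi+\psi(s)-A')^{-1}-\Tr B .
\]
On the disc $|s-i|\le\varrho:=\sigma^{-1/10}/L$, Lemma \ref{compact} (i) gives $h_E(s)=i+h_E'(i)(s-i)+o(1)$. It also gives $\psi(s)=i+o(1)$ and $|\psi'(s)|\le1+C\sigma L$.

Apply Proposition \ref{local} to $A/\sqrt{1-\sigma}+W'$, with $v\asymp1/\sigma$ and $\eta\asymp1$. With probability tending to one, $|\Delta|\le\sigma^{-1/20}$ on a $\sigma^3$-net of the disc. Near the points of the net, the Ward identity and the bound $L\le2\sigma^{-2}$ give $|\Delta'|\le C\sigma^{-2}$. Hence, on the whole disc,
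\[
\tilde h(\psi(s))-i=h_E'(i)(s-i)+O(\sigma^{-1/20}).
\]
By Rouch\'e's theorem the left side has a zero $s_1$ with $|s_1-i|<\varrho/2$. By Cauchy's estimate its derivative at $s_1$ is $h_E'(i)(1+o(1))$. Thus $\tilde s=\psi(s_1)$ satisfies
\[
\tilde s=i+o(1),\qquad\tilde h(\tilde s)=i,\qquad|\tilde h'(\tilde s)|\ge c\min(L,1/\sigma)\to\infty .
\]
Proposition \ref{kernels} (ii), applied to $s\mapsto\Im\tilde s\cdot\tilde h(\Re\tilde s+s\Im\tilde s)$, concludes the proof. \qed

\subsection{At edges and merging points: proof of Theorems \ref{thmA} and \ref{thmP}}

Let $\vs=\max(|S_3|^{1/3},S_4^{1/4})$ and $\hat b_j=b_j/\vs\in[-1,1]$. Since $\max|b_j|\le\vs\le\max|b_j|^{1/3}$, assumption $(H_3)$ is the alternative required in Proposition \ref{conv}. As $|S_3|,S_4\le1$, it holds under the condition of either theorem. By \eqref{zeta},
\begin{equation}\label{edgeh}
h_{d,\zeta,\vs}(s)=\sum_j\frac{\hat b_j^3s^2}{1+\hat b_js}=\frac{S_3}{\vs^3}s^2-s^3\sum_j\frac{\hat b_j^4}{1+\hat b_js}.
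\end{equation}
Lemma \ref{compact} (ii) applies to these functions. Every limit $h$ has a zero of order two or three at the origin, so it belongs to $\cH$. Under \eqref{condA} the limit is $s^2$, and under the condition of Theorem \ref{thmP} it is $-s^3$. Proposition \ref{conv} gives the convergence of the point processes.

Conversely, let $\vs'$ be the scale used in the theorem, $S_3^{1/3}$ or $S_4^{1/4}$. If $\vs'/\vs\to0$ along a subsequence, the limit at scale $\vs'$ is empty along it, since no $\cP_h$ has a fixed atom. So $\vs'\asymp\vs$, and Lemma \ref{ident} applies to every limit $h$ of $h_{d,\zeta,\vs'}$. As $h(0)=0$, we get $h=s^2$ in the first case and $h=-s^3$ in the second. In the first case, $h'''(0)=0$ gives \eqref{condA}. In the second, $h''(0)=0$ and the absence of poles give the condition of Theorem \ref{thmP}.

It remains to check \eqref{label} for the GUE under \eqref{condA}. Take $s_0=1+i$. Let $\Gamma_l$ and $\Gamma_r$ be the parts of $1+\Gamma$ in $\{\Re z\le0\}$ and $\{\Re z\ge2\}$, each closed by a vertical segment. The poles $-1/\hat b_j$ leave every compact set, so for large $N$ exactly $n_+$ of them are inside $\Gamma_r$ and the others are inside $\Gamma_l$. Split \eqref{joh} accordingly as $K_l+K_r$, with $w\in1+i\R$.

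For distinct poles, \eqref{joh} equals $\sum_je^{a_jx}\psi_j(y)$, where $\int e^{a_ky}\psi_j(y)dy=\delta_{jk}$ by Fourier inversion. Hence $K_l^2=K_l$, $K_r^2=K_r$, $K_lK_r=K_rK_l=0$ and $\Tr K_r=n_+$. These identities extend to multiple poles by continuity. Fix $x$, and let $\mathbf 1_+$ and $\mathbf 1_-$ be the indicators of $(x,\infty)$ and $(-\infty,x)$. Then
\begin{align*}
\E n(x)-n_+&=\Tr\mathbf 1_+K_l-\Tr\mathbf 1_-K_r,\\
\operatorname{Var}n(x)&=\Tr\mathbf 1_+K_l-\Tr(\mathbf 1_+K_l)^2+\Tr\mathbf 1_-K_r-\Tr(\mathbf 1_-K_r)^2+2\Tr\mathbf 1_+K_l\mathbf 1_-K_r .
\end{align*}
By Lemma \ref{contour}, $|K_l(u,y)|\le C_xe^{-y}$ for $u\ge x$, and $|K_r(u,y)|\le C_xe^{2u-y}$ for $u\le x$. So dominated convergence applies to all these traces. The kernel $K_l$ tends to the Airy kernel. The kernel $K_r$ tends to $0$, because $e^{-z^3/3}$ is holomorphic with Gaussian decay inside $\Gamma_r$. Hence the mean and variance of $n(x)-n_+$ converge to those of the number of Airy points above $x$. These tend to zero as $x\to\infty$, which proves \eqref{label}. \qed

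\subsection{The largest eigenvalues: proof of Theorem \ref{thmT}}

By \eqref{edgeh}, $h_{d,\zeta,\vs}=h_{\theta^N}$ with $\vs=S_3^{1/3}$. The map $\theta\mapsto h_\theta$ is continuous on $\nabla$, since $\sum_{j>n}\theta_j^4\le n^{-1/3}$. Write $h=h_\theta$ and normalize $\Phi(0)=1$. We have
\[
h(s)=\int_{[0,1]}\frac{s^2}{1+us}\,\pi_\theta(du),\qquad\pi_\theta=\Big(1-\sum_j\theta_j^3\Big)\delta_0+\sum_j\theta_j^3\delta_{\theta_j}.
\]
From this formula we read off the following, for $l\ge1$ and $t>0$:
\begin{equation}\label{hfacts}
l/2\le h(l)\le l^2,\qquad h^{(j)}(l)=O(h(l)),\qquad\Im h(l+it)\ge t/2 .
\end{equation}
The last bound gives $|\Phi(l+it)|\le\Phi(l)e^{-t^2/4}$. Hence $|\sfp(y)|\le C\Phi(l)e^{-ly}$ for all real $y$, and $\int e^{ly}\sfp(y)dy=\Phi(l)$ for $l>1$.

All the poles of $h$ lie in $(-\infty,-1]$. So $K_h$ is given by \eqref{joh} with $z\in\Gamma_l$ and $\Re w\ge1$, and $\sfq$ may be computed on $\Gamma_l$. This is clear when $h_\theta$ is finite, and it extends to all of $\nabla$ by density and dominated convergence. Thus, for $x\ge0$ and $l\ge1$, uniformly in $\theta$,
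\begin{equation}\label{topbound}
K_h(x,y)=\int_0^\infty\sfq(x+u)\sfp(y+u)\,du,\qquad|K_h(x,y)|\le C\Phi(l)e^{-ly}.
\end{equation}

\paragraph{Proof of (i).} With $l=1$, \eqref{topbound} gives \eqref{label} with $n_+=0$, and Proposition \ref{conv} gives the convergence. For the GUE, $x\mapsto\P(\lambda_1\le x)$ is log-concave by Pr\'ekopa's theorem, because $\lambda_1$ is a convex function of $W$. So the distribution function of the largest point $\xi_1$ of $\cP_h$ is log-concave. It tends to $1$ at $+\infty$, and it is not constant by Lemma \ref{nonconst}. Therefore it tends to $0$ at $-\infty$.

\paragraph{Proof of (ii).} The condition says that $\theta^N\to0$, and it is sufficient by (i). Suppose that it fails and that $\lambda_1$ has Tracy--Widom fluctuations. Along a subsequence, $\theta^N\to\theta$ with $\theta_1>0$. By (i) and the convergence of types, $\xi_1$ has the law of $\alpha\xi_{TW}+\beta$ with $\alpha>0$. The tail $\P(\xi_{TW}>x)\sim e^{-4x^{3/2}/3}/(16\pi x^{3/2})$, see \cite{TW1}, and Laplace's method give, as $k\to\infty$,
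\begin{equation}\label{JTW}
J(k):=\int_0^\infty e^{kx}\,\P(\xi_1>x)\,dx\asymp k^{-5/2}e^{\alpha^3k^3/12+\beta k}.
\end{equation}

We now compute $J(k)$ from the kernel. Let $a=-1/\theta_1$ be the largest zero of $\Phi$, and $m\ge1$ its multiplicity. Moving the vertical segment of $\Gamma_l$ across $a$, we get $\sfq(x)=e^{ax}(\Pi(x)+O(e^{-2\epsilon x}))$ for $x\ge0$, where $\epsilon>0$ and $\Pi$ is a polynomial of degree $m-1$. Let $n(x)$ now count the points of $\cP_h$ above $x$. By \eqref{topbound},
\begin{align*}
\int_0^\infty e^{kx}\,\E n(x)\,dx&=k^{-2}\int_0^\infty(e^{ku}-1-ku)\,\sfq(u)\sfp(u)\,du\\
&=k^{-2}\big[(\Pi(\partial)\Phi)(k+a)+O(k+\Phi(k+a-\epsilon))\big]\\
&\asymp k^{-2}h(k+a)^{m-1}\Phi(k+a),
\end{align*}
where the last step uses \eqref{hfacts}. Moreover, by \eqref{topbound},
\[
0\le\E n(x)-\P(\xi_1>x)\le\E[n(x)(n(x)-1)]\le C\Phi(l)^2e^{-2lx}.
\]
With $l=(k+1)/2$, this difference contributes $O(\Phi(l)^2)$. Since $h(s)/s$ is nondecreasing on $(0,\infty)$, so is $s^{-2}\log\Phi(s)$. Thus $\Phi(k+a)\ge\Phi(l)^3$ for large $k$, and the contribution is negligible.

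Comparing with \eqref{JTW}, we obtain
\[
\phi(k):=\log\Phi(k+a)-\frac{\alpha^3k^3}{12}-\beta k=-\frac12\log k-(m-1)\log h(k+a)+O(1).
\]
So $\phi(k)=O(\log k)$ and $\phi(k)\to-\infty$. On the other hand, $\phi''''(k)=-6\sum_j(k+a-a_j)^{-4}<0$. The bound $\phi=O(\log k)$ then forces successively $\phi'''\ge0$, $\phi''\le0$ and $\phi'\ge0$. This contradicts $\phi\to-\infty$. \qed

\end{document}
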